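# Balanced partitions of vector sequences: near-optimal bounds in the maximum norm and in smooth norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bárány and Doerr proved that every sequence in the unit ball of a $d$-dimensional normed space can be split into $r$ subsequences whose partial sums stay within $2.0005\,d$ of their fair share. We prove, for every norm, a bound in terms of the expected size of a martingale with about $d\log d$ steps. In the maximum norm the bound is $O(\sqrt d\,\log d)$, where the best bound independent of the length of the sequence was $O(d)$. In $\ell_p^d$, $2<p<\infty$, it is $O(\sqrt{pd\log d})$. Both are optimal up to a logarithmic factor. The same bounds hold for signed partial sums and for the Steinitz constant.

## 1. Introduction

Let $X=(\mathbb R^d,\|\cdot\|)$ have unit ball $B$, and let $v_1,v_2,\dots\in B$. The *error* of a partition of the indices into classes $I_1,\dots,I_r$ is
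$$\sup_{t,\ell}\Big\|\sum_{i\le t,\ i\in I_\ell}v_i-\frac1r\sum_{i\le t}v_i\Big\|.$$
For $r=2$, minimizing the error is the problem of choosing signs so that all signed partial sums are small.

### Previous results

- Bárány and Grinberg [BG] obtained error at most $d$ for $r=2$. Bárány and Doerr [BD] obtained $2.0005\,d$ for every $r$ and every norm, and $4.2\,d$ for a selection version. They remarked that much better bounds are likely to hold for particular norms.
- For the Euclidean norm, the optimal bound $O(\sqrt d)$ for signs was proved in 2026 by OpenAI [OA], building on Guo, Fang and Lu [GFL]. It extends to all $r$ by the recursion of Doerr and Srivastav [DS]. Comparing norms then gives $O(d^{\max(1/p,\,1-1/p)})$ in $\ell_p^d$. This is optimal for $p\le2$, but is only $O(d)$ for $p=\infty$.
- For signs in the maximum norm, Spencer [Sp] proved $O(\sqrt d)$ for sequences of length $n=O(d)$, and Banaszczyk [B2] proved $O(\sqrt{d\log n})$. The bound $O(\sqrt d)$ is conjectured for all $n$; see [DJJ]. To my knowledge, no $o(d)$ bound independent of $n$ was known, even for $r=2$.

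### New results

Let $\epsilon_1,\epsilon_2,\dots$ be independent uniform signs, and put
$$m_T=\sup\ \mathbb E\Big\|\sum_{t=1}^T\epsilon_tw_t\Big\|,\qquad m(X)=m_{\lceil d\log 2d\rceil}.$$
The supremum is over all functions $w_t=w_t(\epsilon_1,\dots,\epsilon_{t-1})$ with values in $B$. The sequence $m_T$ is nondecreasing and subadditive, and $m_1=1$. Throughout, $C$ denotes an absolute constant that may change from line to line.

**Theorem 1 (partitions).** *For every norm and every $r\ge2$, every finite or infinite sequence in $B$ has a partition into $r$ classes with error at most $C\,m(X)$.*

*More generally, let $V_1,V_2,\dots$ be finite lists of vectors in $B$, each with at least $r$ entries. One can select $r$ different entries $v_{i1},\dots,v_{ir}$ of each $V_i$ so that, for all $t$ and $\ell$,*
$$\Big\|\sum_{i\le t}\big(v_{i\ell}-\operatorname{mean}V_i\big)\Big\|\le C\,m(X).$$

We deduce this from the case of signs.

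**Theorem 2 (signs).** *For any $v_1,\dots,v_n\in B$ there are signs $\varepsilon_i$ such that $\|\sum_{i\le t}\varepsilon_iv_i\|\le C\,m(X)$ for all $t$.*

**Corollary 3.** *Theorems 1 and 2 hold with the following bounds, uniformly in $r$ and in the length of the sequence.*

| Norm | Previous bound | New bound |
|---|---|---|
| $\ell_\infty^d$ | $O(d)$ [BD] | $O(\sqrt d\,\log 2d)$ |
| $\ell_p^d$, $2<p<\infty$ | $O(d^{1-1/p})$, from [OA] | $O\big(\sqrt{\min(p,\log 2d)\,d\log 2d}\big)$ |
| operator norm on $k\times k$ matrices | $O(k^{3/2})$, from [OA] | $O(k\log 2k)$ |

By Chobanyan's transference theorem [Ch], any bound for signed partial sums that holds for all finite sequences in $B$ also bounds the Steinitz constant. Thus every zero-sum family in $B$ has an ordering with all partial sums of norm at most $C\,m(X)$. In $\ell_\infty^d$ this improves the bound $d$ of Grinberg and Sevast'yanov [GS] to $O(\sqrt d\log 2d)$.

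For every $r$, an error of at least $\sqrt d/5$ is sometimes unavoidable in $\ell_p^d$ for $2\le p\le\infty$, and an error of at least $d/3$ in $\ell_1^d$ (Section 7). So any improvement in the order of the Bárány–Doerr bound must depend on the norm. We claim no improvement for $\ell_p^d$ with $p\le2$, and we do not remove the logarithmic factor for $p>2$.

### Outline

We replace signs by a game whose strategies can be averaged. A one-step inequality for convex functions controls $e^{O(d\log d)}$ steps of this game. To handle arbitrary length, we decompose the sequence so that each long homogeneous stretch counts as a single step, provided that certain jumps and resets are allowed. Averaging over shifts of the decomposition makes these moves legal. The resets leave tiny errors, which we control by playing the same game again. This gives a self-improving inequality for the value of the game.

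## 2. A convex game

Let $0<\kappa\le1$, and let $v_1,\dots,v_n$ be known in advance. In round $t$ of the *$\kappa$-game*, Player chooses a real $a_t$ with $|a_t|\le1+\kappa$. Then Adversary chooses a real $u_t$ with $|u_t|\le1$. Player's loss is
$$\max_t\Big\|\sum_{i\le t}(a_i+u_i)v_i\Big\|.$$
A strategy gives $a_t$ as a function of $u_1,\dots,u_{t-1}$. The value of the game is the infimum, over strategies, of the worst-case loss. Let $R_n(\kappa)$ be the supremum of the value over sequences in $B$ of length at most $n$. Clearly $R_n(\kappa)\le n$.

**Proposition 4.** *There is an absolute constant $C_0\ge2$ such that, with $P=\lceil C_0d/\kappa\rceil$ and $T=\lceil d\log P\rceil$,*
$$R_n(\kappa)\le C\kappa^{-1}m_T+P^{-44}R_n(P^{-20}).$$

*Proof of Theorem 2 from Proposition 4.* Put $\rho=\sup_{0<\kappa\le1}\kappa^2R_n(\kappa)\le n$. Subadditivity gives $m_T\le C(1+\log(1/\kappa))\,m(X)$. Also $R_n(P^{-20})\le P^{40}\rho$. Hence
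$$\kappa^2R_n(\kappa)\le C\,m(X)+\rho/2$$
for every $\kappa$. Since $\rho$ is finite, $R_n(1)\le\rho\le C\,m(X)$.

In the $1$-game we have $|a_t|\le2$, so Adversary can always choose $u_t$ with $a_t+u_t\in\{-1,1\}$. Against a nearly optimal strategy, this produces the required signs. ∎

Sections 3–6 prove Proposition 4. Fix $v_1,\dots,v_n\in B$ and $\kappa$, and set
$$h=100/\kappa,\qquad D=66d,\qquad \tau=P^{-65},\qquad \eta=P^{-2},$$
$$\sigma=P^6,\qquad M=P^8,\qquad L=P^{80},\qquad Q=P^{100}.$$
We take $C_0$ sufficiently large. In particular, $h\le P$ and $5(D+1)\le P$. By John's theorem, we may fix a Euclidean norm $|\cdot|$ with $\|x\|\le|x|\le\sqrt d\,\|x\|$.

## 3. One step

For a function $U$ and a vector $w$, write
$$\Delta_wU=\sup_x\,[U(x+w)+U(x-w)-2U(x)].$$
A *measure with potential $U$* is a probability measure on a finite-dimensional vector space, possibly $\{0\}$, with density proportional to $e^{-U}$, where $U$ is finite and convex. Such a density decays exponentially. Its restriction to any affine subspace can therefore be normalized and has a barycenter.

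The following operation is a version, for functions, of Banaszczyk's transform of convex bodies [B1]. Related transforms are used in [GFL, OA]. For vector balancing in convex order, see also [Er].

**Lemma 5.** *Let $\mu$ have potential $U$, with $\Delta_{hw}U\le2$. Let $H$ be finite, convex and $\mu$-integrable. If $w\neq0$, assume that $H$ tends to $+\infty$ at both ends of every line parallel to $w$. Then*
$$H^w(z)=\min_{|a|\le1+\kappa/2}\ \max_{|u|\le1}H\big(z+(a+u)w\big)$$
*is convex, and $\int H^w\,d\mu\le\int H\,d\mu$.*

*Proof.* The inner maximum is jointly convex in $(z,a)$, so $H^w$ is convex. The case $w=0$ is trivial. Otherwise it suffices to prove the inequality on each line parallel to $w$. Identify the line with $\mathbb R$ so that $w=1$.

Within distance $h$ of its minimizer on the line, $U$ exceeds its minimum by at most $2$. The conditional density is therefore at most $e^2/(2h)\le\kappa/25$.

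Put $\delta=\kappa/2$. Choose $c$ with $H(c-1)=H(c+1)$, and let $\alpha=H(c+1)-\min H$. The minimum is attained in $[c-1,c+1]$. Hence $H$ has slope at least $\alpha/2$ to the right of $c+1$, and at most $-\alpha/2$ to the left of $c-1$.

If $x\ge c+1+\delta$, the choice $a=-1-\delta$ gives
$$H^w(x)\le H(x-\delta)\le H(x)-\delta\alpha/2.$$
By symmetry, $H^w(x)\le H(x)-\delta\alpha/2$ also holds for $x\le c-1-\delta$. On the remaining interval, $a=c-x$ gives $H^w(x)\le H(x)+\alpha$. That interval has length at most $3$, and so has conditional measure at most $\delta/4$. The conditional mean of $H^w-H$ is thus at most $\alpha\delta/4-\frac34\cdot\delta\alpha/2\le0$. ∎

## 4. Decomposing the sequence

### Pieces

For a set $A$ of indices, take the $|A|$-dimensional Euclidean volume of the parallelepiped spanned by $(v_i)_{i\in A}$ and divide it by $\tau^{|A|}$. Call this the *normalized volume* of $A$; it equals $1$ for $A=\varnothing$.

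For a nonempty interval $I\subseteq[n]$, let $\operatorname{vol}I$ be the largest normalized volume of a subset of $I$. Then
$$1\le\operatorname{vol}I\le(\sqrt d/\tau)^d<P^D.$$
For the empty interval put $\operatorname{vol}I=0$.

We define *level-$k$ intervals*, each with $\operatorname{vol}I<P^k$, by downward induction. The only level-$D$ interval is $[n]$. Given a level-$k$ interval $I$ with $k\ge1$, repeatedly cut off the shortest initial segment with $\operatorname{vol}\ge P^{k-1}$, for as long as possible. These segments $J_1,J_2,\dots$ are the *pieces* of $I$.

The level-$(k-1)$ intervals inside $I$ are the final remainder and the pieces with their last index removed. Level-$0$ intervals are empty. Each index lies in at most $D$ pieces.

For a piece $J$, choose $A_J\subseteq J$ attaining $\operatorname{vol}J$. The vectors indexed by $A_J$ form a basis of a subspace $S_J$. Let $\pi_J$ be the orthogonal projection onto $S_J$. Coordinates in $S_J$ always refer to this basis.

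**Lemma 6.** *Let $J$ be a piece of $I$.*

1. *For $t\in I$, we have $|v_t-\pi_Jv_t|\le P\tau$, and the coordinates of $\pi_Jv_t$ have absolute value at most $P$.*
2. *For any $x\in\mathbb R^d$, the coordinates of $\pi_Jx$ have absolute value at most $|x|/\tau$.*

*Proof.* Part 1 is trivial for $t\in A_J$. Otherwise, adding $t$ to $A_J$ multiplies the normalized volume by $|v_t-\pi_Jv_t|/\tau$. Replacing $i\in A_J$ by $t$ multiplies it by at least the absolute value of the $i$th coordinate of $\pi_Jv_t$. Since $\operatorname{vol}I\le P\operatorname{vol}J$, part 1 follows.

Deleting an index from $A_J$ cannot increase the normalized volume. So each basis vector is at distance at least $\tau$ from the span of the others. This gives part 2. ∎

### Runs and blocks

Fix a residue $s$ modulo $L$. The pieces do not depend on $s$, but the following objects do.

In each level-$k$ interval $I$, *mark* the pieces $J_j$ with $j\equiv s\pmod L$. Suppose that at least two pieces are marked. The pieces from the first marked one up to, but excluding, the last marked one form a *run* $g$ of level $k$. The first marked piece $J$ is its *entry piece*, and we write $S_g=S_J$ and $\pi_g=\pi_J$.

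Split the run into *blocks* of level $k$, each consisting of $L$ consecutive pieces. The marked piece immediately after a block is its *exit piece*. Whether or not $I$ has a run, at most $2L$ of its pieces lie outside the run.

We now partition level intervals, pieces and blocks into *items*. Each item is a single index or a run.

- The items of a piece are its last index and the items of the level interval obtained by removing that index.
- The items of a level interval are its run (if any), the items of its pieces outside the run, and the items of its remainder. An empty interval has no items.
- The items of a block are the items of its $L$ pieces.

We also regard $[n]$ as a *root block* of level $D+1$, with the items of the level-$D$ interval $[n]$.

Every run is an item of exactly one block, and that block has higher level. The blocks thus form a tree. Blocks of the same level are disjoint.

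Give a single index weight $1$, and a run of level $j$ weight $Q^j$. The items of a level-$k$ interval have total weight at most $2Q^k$. Indeed, by induction each piece contributes at most $3Q^{k-1}$, and
$$Q^k+(2L+1)\,3Q^{k-1}\le2Q^k.$$
Consequently the total weight $\omega$ of the items of a level-$k$ block, including the root, satisfies
$$\omega\le3LQ^{k-1}.\tag{1}$$

For a block $\beta$, let $E_\beta=\operatorname{span}\{v_t:t\in\beta\}$. Among these vectors choose a basis of $E_\beta$ of maximum volume, called the *basis of $\beta$*. Let $\langle\cdot,\cdot\rangle_\beta$ and $|\cdot|_\beta$ be the Euclidean structure in which it is orthonormal. By maximality, each $v_t$ with $t\in\beta$ has coordinates in $[-1,1]$. Therefore
$$|v_t|_\beta\le\sqrt d\quad(t\in\beta),\qquad |y|\le d\,|y|_\beta\quad(y\in E_\beta).\tag{2}$$
If $J$ is a piece of a level interval containing $\beta$, Lemma 6 also gives
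$$|y-\pi_Jy|\le\sqrt d\,P\tau\,|y|_\beta\qquad(y\in E_\beta).\tag{3}$$

## 5. An auxiliary game with jumps

The *game of a block $\beta$* is defined recursively. Adversary first announces $\xi_\beta\in E_\beta$ with $|\xi_\beta|_\beta\le1$. A vector $Y_\beta\in E_\beta$ starts at $0$, and the items of $\beta$ are processed from left to right.

- At a single index $t$, Player chooses $|a_t|\le1+\kappa/2$ and Adversary then chooses $|u_t|\le1$. The vector $(a_t+u_t)v_t$ is added to $Y_\beta$.
- At a run $g$, Player chooses a *jump* $w_g\in S_g$, which is added to $Y_\beta$. Then the games of the blocks of $g$ are played in order, while $Y_\beta$ stays fixed.

Write $Y_\beta(t)$ for the value just after index $t\in\beta$ is played, and $Y_\beta^{\rm end}$ for the final value. A strategy is *legal* if it guarantees
$$|Y_\beta|_\beta\le M\ \text{ at all times},\qquad\langle\xi_\beta,Y_\beta^{\rm end}\rangle_\beta\le\eta,\tag{4}$$
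and likewise for every block below $\beta$.

Define $Z_\beta(t)=Y_\beta(t)$ if $t$ is an item of $\beta$. Otherwise $t$ lies in a block $\gamma$ of a run $g$ that is an item of $\beta$, and we put
$$Z_\beta(t)=Y_\beta(t)+\pi_gZ_\gamma(t).$$
For a convex function $W$, let $\operatorname{val}_\beta(W)$ be the infimum, over legal strategies, of the worst-case value of $\max_{t\in\beta}W(Z_\beta(t))$.

A strategy gives Player's moves as functions of Adversary's earlier moves. For fixed moves of Adversary, all the vectors $Y$ and $Z$ are affine in Player's moves. In particular, a convex combination of legal strategies is legal.

The point of the next lemma is that its bound does not depend on the number of blocks in a run.

**Lemma 7.** *Let $\beta$ be a block of level $k$, and let $\pi$ be the orthogonal projection onto a subspace $S\subseteq\mathbb R^d$. Let $\nu$ be a measure on $S$ with barycenter $0$ and potential $U$. Assume that*
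$$\Delta_{h\pi(v_t+e)}U\le2-k/P\qquad\text{whenever }t\in\beta,\ e\in\mathbb R^d,\ |e|\le kP\tau.\tag{5}$$
*Then every convex $W:S\to(0,\infty)$ satisfies*
$$\operatorname{val}_\beta(W\circ\pi)\le Q^k\int W\,d\nu.$$
*In particular, taking $S=\{0\}$, legal strategies exist.*

*Proof.* We use induction on $k$. A block of level $1$ has no runs among its items, so in that case the argument does not use the induction hypothesis.

We may assume $\int W\,d\nu=1$. Fix the announced vector $\xi=\xi_\beta$. Number the items $1,\dots,l$, let $\omega_i$ be their weights, and put $\omega=\sum_i\omega_i$ and $\lambda=\eta/(2\omega)$.

*Penalties.* On $S\times E_\beta$, let $\mu$ be the measure with potential
$$\widehat U(x,y)=U(x)+\frac{|y|_\beta^2}{2\sigma^2}.$$
Its barycenter is $0$. For $y\in E_\beta$ put $\iota y=(\pi y,y)$.

Let $G(x,y)=2\max(|y|_\beta-M/3,\,0)$. We have $\max(a,0)\le\sigma e^{a/\sigma}$, and the Gaussian factor of $\mu$ satisfies $\int e^{|y|_\beta/\sigma}d\mu\le4^d$. Hence
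$$\int G\,d\mu\le2\sigma\,4^de^{-P^2/3}\le\lambda.\tag{6}$$
The last inequality holds for large $C_0$, because (1) gives $\log(1/\lambda)\le Cd\log P$.

If item $i$ is a single index, put $f_i(x,y)=W(x)$. If it is a run $g$, put
$$f_i(x,y)=\max_{\gamma\text{ a block of }g}\operatorname{val}_\gamma\big(z\mapsto W(x+\pi\pi_gz)\big).$$
This function is nonnegative. It is finite, because legal strategies exist by induction and keep $Z_\gamma$ bounded. It is convex, because legal strategies can be averaged.

Define functions on $S\times E_\beta$ backwards, starting from $V_l(x,y)=\langle\xi,y\rangle_\beta$. Put $H_i=V_i+G+\lambda f_i$ and
$$V_{i-1}(z)=\begin{cases}H_i^{\,\iota v_t}(z)&\text{if item $i$ is the index }t,\\[2pt] \min_{w\in S_g}H_i(z+\iota w)&\text{if item $i$ is the run }g.\end{cases}$$
We have $H_l\ge|y|_\beta-M$, and then $H_i\ge G-M$ for $i<l$. Thus each $H_i$ tends to $+\infty$ with $|y|_\beta$. All the minima are attained, and all these functions are finite and convex.

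*The integral estimate.* We claim that
$$\int V_{i-1}\,d\mu\le\int V_i\,d\mu+\int G\,d\mu+\lambda\omega_i.\tag{7}$$
Proving this for $i=l,l-1,\dots$ also shows that each $V_i$ is integrable.

Suppose item $i$ is an index $t$. By (5) and (2),
$$\Delta_{h\iota v_t}\widehat U\le2-k/P+h^2d/\sigma^2\le2,$$
so (7) follows from Lemma 5.

Suppose item $i$ is a run $g$ of level $j\le k-1$. Condition $\mu$ on a coset of $\iota(S_g)$, and let $b=(x_0,y_0)$ be the conditional barycenter. In the parametrization $w\mapsto b+\iota w$, the conditional measure is a measure $\nu'$ on $S_g$ with barycenter $0$ and potential $U'(w)=\widehat U(b+\iota w)$.

We check (5) for $U'$, $\pi_g$ and each block of $g$. Let $t\in g$ and $|e|\le jP\tau$, and put $w=\pi_g(v_t+e)$. By Lemma 6,
$$|w-v_t|\le(j+1)P\tau\le kP\tau,$$
and the coordinates of $w$ in $S_g$ are at most $(j+1)P\le P^2$ in absolute value. The entry piece lies in $\beta$, so (2) gives $|w|_\beta\le d^{3/2}P^2\le P^4$. Therefore
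$$\Delta_{hw}U'\le\Delta_{h\pi w}U+\frac{h^2|w|_\beta^2}{\sigma^2}\le2-\frac kP+\frac1{P^2}\le2-\frac jP.$$

The induction hypothesis now gives
$$f_i(b)\le Q^j\int W(x_0+\pi w)\,d\nu'(w).$$
By Jensen's inequality, $(V_i+G)(b)$ is at most the conditional mean of $V_i+G$. Moreover $V_{i-1}\le H_i(b)$ on the whole coset. Integrating over the cosets proves (7), since $\omega_i=Q^j$.

Now $\int V_l\,d\mu=0$ and $l\le\omega$. Jensen's inequality, (6) and (7) give
$$V_0(0)\le\int V_0\,d\mu\le2\lambda\omega=\eta.$$

*The strategy.* At item $i$, Player chooses a minimizer in the definition of $V_{i-1}$ at the current point $\iota Y_\beta$. Let $z_i$ be the value of $\iota Y_\beta$ after this step or jump, and let $z_0=0$. In each block of a run, Player then uses a legal strategy that keeps $W(\pi Z_\beta(t))\le f_i(z_i)+1$. Such strategies exist by the definition of $f_i$.

We have $H_i(z_i)\le V_{i-1}(z_{i-1})$ for every $i$. Summing gives
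$$\langle\xi,Y_\beta^{\rm end}\rangle_\beta+\sum_{i=1}^l\big(G(z_i)+\lambda f_i(z_i)\big)\le\eta.\tag{8}$$
The penalties are nonnegative, so the second condition in (4) holds. If $M^*$ is the largest value of $|Y_\beta|_\beta$ during the play, then (8) gives $2(M^*-M/3)\le\eta+M^*$. Hence $M^*\le M$, and the strategy is legal.

Finally, (8) gives $\lambda f_i(z_i)\le\eta+M\le2M$. By (1), for every $t\in\beta$,
$$W(\pi Z_\beta(t))\le4M\omega/\eta+1\le12P^{90}Q^{k-1}+1\le Q^k.\qquad∎$$

We apply this to the root. The potential is built from the norm by the usual martingale method of constructing smooth convex functions; compare Pisier [Pi].

**Lemma 8.** *The root game has a legal strategy that guarantees, for all $t$,*
$$\Big\|\sum_{\beta\ni t}Y_\beta(t)\Big\|\le Ch\,m_T.$$

*Proof.* For $0\le j\le T$, let
$$\phi_j(x)=\sup\mathbb E\Big\|x+\sum_{t\le j}\epsilon_tw_t\Big\|,$$
with the supremum as in the definition of $m_j$. These functions are even and convex, and $\|x\|\le\phi_j(x)\le\|x\|+m_T$. For $v\in B$, taking $v$ as the first step shows that
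$$\phi_j(x+v)+\phi_j(x-v)\le2\phi_{j+1}(x).$$
Put
$$U(x)=\frac1{2m_T}\sum_{j=0}^{T-1}\phi_j\Big(\frac x{2h}\Big).$$
Telescoping gives $\Delta_{hw}U\le1$ whenever $\|w\|\le2$. Also
$$U(0)\le T/2,\qquad U(x)\ge\frac{T\|x\|}{4h\,m_T}.\tag{9}$$

The measure $\nu$ on $\mathbb R^d$ with potential $U$ is symmetric and satisfies (5) for the root. Take $W=e^{U/2}$. Convexity gives $e^{-U(x)/2}\le e^{U(0)/2}e^{-U(x/2)}$, so $\int W\,d\nu\le2^de^{T/4}$. Since $Q^{D+1}\le e^{CT}$, Lemma 7 provides a legal strategy with $U(Z_{\rm root}(t))\le CT$. By (9), $\|Z_{\rm root}(t)\|\le Ch\,m_T$.

Let $\beta_0\supseteq\beta_1\supseteq\cdots$ be the blocks containing $t$, with $\beta_0$ the root. For $i\ge1$, let $\pi_i$ be the projection of the run of which $\beta_i$ is a block. Then
$$Z_{\rm root}(t)=\sum_{i\ge0}\pi_1\cdots\pi_iY_{\beta_i}(t).$$
Orthogonal projections satisfy $|y-\pi_1\cdots\pi_iy|\le\sum_{j\le i}|y-\pi_jy|$. By (3) and (4), removing all the projections changes the sum by at most $D^2\sqrt d\,P\tau M\le1$. ∎

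## 6. Returning to the original game

The auxiliary game forgets $Y_\beta^{\rm end}$ when a block $\beta$ ends. In the original game, we will cancel most of this vector using the exit piece $J$ of $\beta$. What remains is described by the linear map
$$\Lambda_\beta y=y-\pi_Jy\qquad(y\in E_\beta).$$
By (3), $|\Lambda_\beta y|\le\sqrt d\,P\tau|y|_\beta$.

We now choose the vectors $\xi_\beta$ ourselves, so that these remainders do not accumulate. Put
$$\kappa'=P^{-20},\qquad N=P^{18},$$
so that $N\kappa'=\eta$ and $N\eta=M^2$. Write $\beta<t$ if every index of $\beta$ is less than $t$.

**Lemma 9.** *Suppose Player uses a legal strategy. At the start of each non-root block $\beta$, one can choose $\xi_\beta$ and a vector $p_\beta\in E_\beta$ with $|p_\beta|_\beta\le5\eta$, depending only on the earlier play, so that for all $t$*
$$\Big\|\sum_{\beta<t}\Lambda_\beta\big(Y_\beta^{\rm end}+p_\beta\big)\Big\|\le P^{-44}\big(R_n(\kappa')+1\big).$$

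*Proof.* There are vectors $z_1,\dots,z_{n_0}$ in Euclidean $\mathbb R^d$, of length at most $2\sqrt d$, such that the zonotope $\frac1{n_0}\sum_i[-z_i,z_i]$ lies between the balls of radii $1$ and $1+\kappa'$. Indeed, a uniform unit vector $\theta$ satisfies $\mathbb E|\langle x,\theta\rangle|=c_d|x|$ with $c_d\ge\sqrt{2/(\pi d)}$. By the law of large numbers, applied uniformly on the unit sphere, a large sample of the vectors $(1+\kappa'/2)\theta/c_d$ works. Projecting gives vectors $z_{\beta,1},\dots,z_{\beta,n_0}$ with the same properties in each space $(E_\beta,|\cdot|_\beta)$.

Fix a level $k\le D$. For each $i\le n_0$, run a separate $\kappa'$-game on the sequence of vectors $N\Lambda_\beta z_{\beta,i}$, where $\beta$ runs through the level-$k$ blocks from left to right. This sequence is known in advance and has at most $n$ terms. Each term has norm at most $2dNP\tau\le P^{-45}$. So there is a strategy with loss at most $P^{-45}(R_n(\kappa')+1)$.

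At the start of $\beta$, these strategies propose numbers $a_{\beta,i}$. Put
$$c=\frac N{n_0}\sum_ia_{\beta,i}z_{\beta,i}.$$
Then $|c|_\beta\le N(1+\kappa')^2\le N+3\eta$. Let $c'$ be the point nearest to $c$ in the $|\cdot|_\beta$-ball of radius $N-2\eta$. Choose
$$p_\beta=c-c',\qquad\xi_\beta=-c'/N.$$
Then $|p_\beta|_\beta\le5\eta$ and $|\xi_\beta|_\beta\le1$. When $\beta$ ends, (4) gives
$$|Y_\beta^{\rm end}-c'|_\beta^2\le M^2+2N\eta+(N-2\eta)^2\le N^2.$$
Hence we can write $Y_\beta^{\rm end}-c'=\frac N{n_0}\sum_iu_{\beta,i}z_{\beta,i}$ with $|u_{\beta,i}|\le1$. Use $u_{\beta,i}$ as Adversary's reply in the $i$th game. Then
$$\Lambda_\beta\big(Y_\beta^{\rm end}+p_\beta\big)=\frac1{n_0}\sum_i(a_{\beta,i}+u_{\beta,i})\,N\Lambda_\beta z_{\beta,i}.$$
The sum over the level-$k$ blocks $\beta<t$ is therefore an average of partial sums in the $n_0$ games. Its norm is at most $P^{-45}(R_n(\kappa')+1)$. Summing over the $D\le P$ levels proves the lemma. ∎

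*Proof of Proposition 4.* For each residue $s$, simulate the root game with the strategy of Lemma 8 and the choices of Lemma 9. For the root take $\xi=p=0$. All $L$ simulations use the same numbers $u_t$, namely those played by Adversary in the real $\kappa$-game.

Fix $s$. Attach to each piece $J$ a vector $q_J\in S_J$:
$$q_J=\begin{cases}w_g&\text{if $J$ is the entry piece of a run }g,\\ -\pi_J(Y_\beta^{\rm end}+p_\beta)&\text{if $J$ is the exit piece of a block }\beta,\\ 0&\text{otherwise.}\end{cases}$$
The cases are exclusive, and $q_J=0$ unless $J$ is marked. The vector $q_J$ is known before the first index of $J$ is played. By (2) and (4), $|q_J|\le2dM$. By Lemma 6, its coordinates are at most $2dM/\tau\le P^{74}$ in absolute value.

Expand each $q_J$ in the basis indexed by $A_J\subseteq J$, and each $p_\beta$ in the basis of $\beta$. Let $a_t^{(s)}$ be the simulated move $a_t$ plus all the coefficients attached to the index $t$ in these expansions. It depends only on $u_1,\dots,u_{t-1}$. In the real game, Player plays
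$$\bar a_t=\frac1L\sum_sa_t^{(s)}.$$

Each index lies in at most $D$ non-root blocks for each $s$. It lies in at most $D$ pieces, and each piece is marked for exactly one $s$. Hence
$$|\bar a_t|\le1+\kappa/2+5\eta D+DP^{74}/L\le1+\kappa,$$
so these moves are allowed.

To bound the loss, fix $s$ and $t$. The definition of the auxiliary game gives
$$\sum_{i\le t}(a_i+u_i)v_i+\sum_{g:\,\min g\le t}w_g=\sum_{\beta\ni t}Y_\beta(t)+\sum_{\beta<t}Y_\beta^{\rm end}.$$
The exit piece of $\beta$ has begun by time $t$ exactly when $\beta<t$. It follows that
$$\sum_{i\le t}\big(a_i^{(s)}+u_i\big)v_i=\sum_{\beta\ni t}Y_\beta(t)+\sum_{\beta<t}\Lambda_\beta\big(Y_\beta^{\rm end}+p_\beta\big)+\sum_{\beta\ni t}p_\beta^{\le t}-\sum_{J\ni t}q_J^{>t}.$$
Here a superscript restricts an expansion to the indicated indices.

Lemmas 8 and 9 bound the first two sums on the right. The third has norm at most $5\eta dD\le1$. In the fourth, each of at most $D$ pieces contributes at most $dP^{74}$, and does so for only one residue $s$. Its average over $s$ therefore has norm at most $DdP^{74}/L\le1$.

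Averaging the identity over $s$, we find that Player's loss is at most
$$Ch\,m_T+P^{-44}\big(R_n(\kappa')+1\big)+2.$$
Since $h=100/\kappa$ and $m_T\ge1$, this proves Proposition 4, and with it Theorem 2. ∎

## 7. Partitions, particular norms and lower bounds

*Proof of Theorem 1.* We combine binary rounding, as in [LSV], with recursive splitting, as in [DS, BD]. By König's lemma, it suffices to treat finitely many lists. Let $K=C\,m(X)$ be the bound of Theorem 2.

Write $V_i=(w_{ij})_j$. Let $x_{ij}\in[0,1]$ be weights such that each row sum $\sum_jx_{ij}$ is an integer. We claim that there are $y_{ij}\in\{0,1\}$ with the same row sums and
$$\Big\|\sum_{i\le t}\sum_j(y_{ij}-x_{ij})w_{ij}\Big\|\le2K\qquad\text{for all }t.\tag{10}$$

Suppose first that all weights are multiples of $2^{-k}$, with $k\ge1$. Each row contains an even number of odd multiples, which we pair up. Apply Theorem 2 to the vectors $(w_{ij}-w_{ij'})/2$ given by the pairs, listed in order of $i$. For a pair with sign $\varepsilon$, add $\varepsilon2^{-k}$ to $x_{ij}$ and subtract it from $x_{ij'}$.

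The weights stay in $[0,1]$, keep their row sums, and become multiples of $2^{1-k}$. Each weighted partial sum changes by at most $2^{1-k}K$. Iterating gives (10). General weights are limits of dyadic weights with the same row sums. Since there are only finitely many possible $y$, the claim follows.

Now apply (10) with $x_{ij}=r/|V_i|$. This selects sublists of size $r$, and changes the partial sums of the list means by at most $2K/r$. Next, split the lists recursively. When their common size is $a\ge2$, apply (10) with all weights equal to $\lfloor a/2\rfloor/a$. This gives parts of sizes $\lfloor a/2\rfloor$ and $\lceil a/2\rceil$. Passing to the parts of size $b$ changes the partial sums of the means by at most $2K/b$.

Along each branch, the sizes $r=r_0>r_1>\dots>1$ satisfy $r_{j+1}\le\frac23r_j$. The total error is therefore at most $2K\sum_j1/r_j\le6K$. This proves the selection statement. The partition statement is the case of the lists $V_i=(v_i,0,\dots,0)$ of length $r$. ∎

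*Proof of Corollary 3.* In $\ell_\infty^d$, each coordinate $\zeta$ of $\sum_{t\le T}\epsilon_tw_t$ satisfies $\mathbb Ee^{a\zeta}\le e^{a^2T/2}$ for all real $a$. Hence $m_T\le\sqrt{2T\log2d}$.

For $2\le p<\infty$, both the $\ell_p$ norm and the Schatten $p$-norm satisfy [BCL]
$$\|x+y\|^2+\|x-y\|^2\le2\|x\|^2+2(p-1)\|y\|^2.$$
Iterating gives $m_T\le\sqrt{(p-1)T}$.

For $p\ge\log2d$, the $\ell_p^d$ norm is within a factor $e$ of the maximum norm. The operator norm on $k\times k$ matrices is within a factor $e$ of the Schatten norm with $p=2+\log k$, and has $d=k^2$. Substituting $T=\lceil d\log2d\rceil$ gives all the bounds in the table. ∎

**Lower bounds.** Fix $r\ge2$ and $2\le p\le\infty$. Let $d'$ be the power of two in $(d/2,d]$, and let $A$ be a $d'\times d'$ Hadamard matrix. Take $\lfloor r/2\rfloor$ copies of each column of $(d')^{-1/p}A$, padded with zeros.

Since $\lfloor r/2\rfloor/r\in[1/3,1/2]$, the final deviation of any class has the form $(d')^{-1/p}Ac$ with every $|c_j|\ge1/3$. Its $\ell_p$ norm is at least
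$$(d')^{-1/2}\|Ac\|_2=\|c\|_2\ge\sqrt{d'}/3\ge\sqrt d/5.$$
The same construction with the coordinate vectors gives error at least $d/3$ in $\ell_1^d$.

Thus, for every $r\ge2$ and every $2\le p\le\infty$, the optimal worst-case error in $\ell_p^d$ lies between $\sqrt d/5$ and $C\sqrt d\,\log2d$.
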